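\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[capitalise]{cleveref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{kor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{ddd}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\crefname{prop}{Proposition}{Propositions}
\crefname{lem}{Lemma}{Lemmas}
\crefname{kor}{Corollary}{Corollaries}
\crefname{ddd}{Definition}{Definitions}
\crefname{rem}{Remark}{Remarks}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\ms}{\mathrm{m}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Gcd}{Gcd}
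\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Controlled modules and cohomological dimension]{Controlled modules and the finiteness of cohomological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a group of type $\FP_\infty$ over $\Q$ has finite rational cohomological dimension as soon as one module with a non-zero fixed vector has finite flat dimension. Consequently, type $\FP$ over $\Q$ is a quasi-isometry invariant, Gorenstein and ordinary rational cohomological dimension agree for groups of type $\FP_\infty$, and Burghelea's conjecture holds at every element whose centraliser is of type $\FP$ over $\Q$. The proof rests on a descent theorem for controlled modules.
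\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is a descent theorem for controlled objects over a finitely generated group $G$. A module over the group ring can be spread out over $G$ by attaching each generator to a point of $G$. One may then forget the action, keep the geometry, and ask whether the module splits off a free one by a map of bounded propagation. We show that, rationally, such a non-equivariant splitting forces the module to have finite projective dimension.

Our main application concerns the question whether the large-scale geometry of a group determines the finiteness of its cohomological dimension. The classical invariance theorems compare the dimensions of two groups which are both assumed to be finite-dimensional. For rational coefficients and groups of type $\FP_\infty$ we remove this assumption.

In \cref{sec:results} we state the results and compare them with earlier work. In \cref{sec:method} we outline the proof and explain where its ingredients come from.

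\subsection{Finiteness of cohomological dimension}\label{sec:results}

Let $k$ be a subring of $\Q$, and let $G$ be a group. We write $\cd_kG$ and $\Gcd_kG$ for the projective and the Gorenstein projective dimension of the trivial $kG$-module $k$. A module is of type $\FP_j$ if it has a projective resolution which is finitely generated in degrees at most $j$. The group $G$ is of type $\FP_j$ over $k$ if the module $k$ is. It is of type $\FP$ over $k$ if it is of type $\FP_\infty$ and $\cd_kG$ is finite.

The following is a flat version of a notion used in \cite{BDT}.

\begin{ddd}\label{def:char}
A $kG$-module $A$ is called characteristic if it has the following properties:
\begin{enumerate}
\item $A$ is flat over $k$ and has finite flat dimension over $kG$.
\item There exist a $G$-fixed element $a$ of $A$ and a $k$-linear map $\lambda\colon A\to k$ with $\lambda(a)=1$.
\end{enumerate}
\end{ddd}

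For $k=\Q$ this is just a module of finite flat dimension with a non-zero fixed vector. Let $d$ be a natural number.

\begin{theorem}\label{thm:main}
Assume:
\begin{enumerate}
\item $G$ is of type $\FP_{d+1}$ over $k$.
\item There exists a characteristic $kG$-module of flat dimension at most $d$.
\end{enumerate}
Then the following assertions hold:
\begin{enumerate}
\item[(a)] There is a positive integer $\Delta$ with $\cd_{k[1/\Delta]}G\le d$. In particular, $\cd_\Q G\le d$.
\item[(b)] If $G$ is residually finite, then it has a subgroup $H$ of finite index with $\cd_kH\le d$.
\end{enumerate}
\end{theorem}

Characteristic modules arise from many sources, which we discuss in \cref{sec:applications}. They lead to the following three results.

\begin{theorem}\label{thm:coarse}
Let $G$ be of type $\FP_\infty$ over $\Q$.
\begin{enumerate}
\item\label{it:emb} If $G$ embeds coarsely into a group $H$, then $\cd_\Q G\le\cd_\Q H$.
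\item\label{it:asdim} We have $\cd_\Q G\le\asdim G$.
\item\label{it:gcd} We have $\cd_\Q G=\Gcd_\Q G$.
\end{enumerate}
\end{theorem}

\begin{kor}\label{kor:qi}
Let $G$ and $H$ be quasi-isometric finitely generated groups.
\begin{enumerate}
\item If $H$ is of type $\FP$ over $\Q$, then so is $G$, and $\cd_\Q G=\cd_\Q H$.
\item If $H$ is of type $\FP$ over $\Z$ and $G$ is residually finite, then $G$ has a subgroup of finite index which is of type $\FP$ over $\Z$.
\end{enumerate}
\end{kor}

\begin{theorem}\label{thm:covers}\mbox{}
\begin{enumerate}
\item\label{it:cover} Let $X$ be a connected finite CW-complex whose universal cover has finite-dimensional rational homology. Then $\pi_1(X)$ is of type $\FP$ over $\Q$.
\item\label{it:quot} Let $\Gamma$ be of type $\FP$ over $\Q$, and let $N$ be a normal subgroup such that $H_*(N;\Q)$ is finite-dimensional. Then $\Gamma/N$ is of type $\FP$ over $\Q$.
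\item\label{it:burg} Let $g$ be an element of infinite order in some group, and assume that its centraliser $Z_g$ is of type $\FP$ over $\Q$. Then $\cd_\Q(Z_g/\langle g\rangle)\le\cd_\Q Z_g-1$.
\end{enumerate}
\end{theorem}

\begin{rem}
Gersten \cite{Ger} proved that quasi-isometric groups of type $\FP$ have the same cohomological dimension. Sauer \cite{Sau}, building on work of Shalom \cite{Sha}, proved the inequality in \cref{thm:coarse}\,\eqref{it:emb} provided that $G$ is amenable or that $\cd_\Q G$ is already known to be finite. See also \cite{Li,Mar}. To our knowledge, it was open whether the finiteness assumption can be dropped, even for groups of type $\FP_\infty$.

The algebraic form of this problem is a conjecture of Talelli \cite{Tal,BDT}. It predicts that a group with finite $\Gcd_\Z$ has a finite-dimensional classifying space for proper actions, and hence finite $\cd_\Q$. Finiteness results of this kind are known for groups in Kropholler's hierarchy \cite{CK,KM}. We obtain the rational conclusion for all groups of type $\FP_\infty$, see \cref{kor:talelli}. \cref{thm:covers}\,\eqref{it:cover} includes the groups which act freely and cocompactly on a finite-dimensional homotopy sphere. The finiteness properties of such groups are studied in \cite{MT}.

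Burghelea \cite{Bur} decomposed the periodic cyclic homology of $\Q\Gamma$ over the conjugacy classes of $\Gamma$. He conjectured that the contributions of elements $g$ of infinite order vanish if $B\Gamma$ is a finite complex; see \cite{EM} for the known cases. The contribution of $g$ vanishes if $Z_g/\langle g\rangle$ has finite rational cohomological dimension. So \cref{thm:covers}\,\eqref{it:burg} proves the conjecture at every element whose centraliser is of type $\FP$ over $\Q$, in particular at every central element. The central case is one of the two hypotheses of the vanishing theorem for tautological classes in \cite{HLLR}.
\end{rem}

\begin{rem}
We do not prove the integral form of Talelli's conjecture. For a torsion-free group which is not residually finite, our method gives no information at the finitely many primes dividing $\Delta$. The assumption on the type of $G$ is also essential to the argument. In particular, we make no claim about Burghelea's conjecture at elements with arbitrary centralisers.
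\end{rem}

\subsection{Controlled objects and descent}\label{sec:method}

We borrow the language of controlled objects from Bunke, Cisinski, Kasprowski and Winges \cite{BCKW}. There, coefficient objects are spread out over a coarse space and morphisms are allowed to propagate along entourages. Equivariant objects are fixed points, and transfers compare the equivariant with the non-equivariant theory. These structures feed into the descent principle of \cite{BEKW}, which takes a finite-dimensional classifying space as an input. Here finite-dimensionality is instead the output. An elementary notion of control for modules suffices, and no theorem of \cite{BCKW} is needed.

The proof has three steps. In \cref{sec:controlled} we show that a characteristic module equips the $d$-th syzygy $M$ of $k$ with a non-equivariant partition of unity of bounded propagation $r$. This allows us to support a resolution of $M$, up to degree $n$, on the complex $K$ of paths in $G$ of length at most $rn$.

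In \cref{sec:separators} we study the geometry of $K$. It has only exponentially many $n$-simplices near each point, and each of them has mass at most $(er/\sqrt n)^n$. So $K$ has very little volume if $n$ is large. We deduce that it can be cut into bounded pieces by successive separators, and that the last separator is empty. The separators are not invariant, but we can choose them at random with an invariant law.

In \cref{sec:transfers} we average over this law. The resulting transfer is an equivariant chain map which vanishes in degree $n$, and this bounds the projective dimension of $M$.

The method of minimal separators is due to Papasoglu \cite{Pap}, and its dependence on the dimension was sharpened by Nabutovsky \cite{Nab}. Our notion of mass is a version of Gromov's mass$^*$ \cite{Gro}. Probability measure preserving actions serve as a substitute for finite covers in related volume estimates of Braun and Sauer \cite{BS} and of Alpert \cite{Alp}. We owe the idea that chains on paths of linear length become negligible in high degrees to a preprint of OpenAI on the Bass trace conjecture \cite{OAI}, which we cite from memory. As we recall it, separators are applied there to chains coming from idempotents, so \cref{thm:covers}\,\eqref{it:burg} is close in spirit to that work. We use none of its results.

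\section{Homological background}\label{sec:background}

This section fixes notation and lists the standard facts that we need, see e.g.\ \cite[Ch.~III and VIII]{Bro}.

Undecorated tensor products are formed over $k$ and carry the diagonal action. We let $C_*(G)$ be the standard complex with $C_j(G)=k[G^{j+1}]$. Its quotient by the tuples with two equal consecutive entries is denoted by $\bar C_*(G)$. Both complexes are free resolutions of $k$. For a simplicial complex $K$ we let $C_*(K)$ be the complex of oriented chains. We indicate the coefficient ring if it differs from $k$.

We will use the following facts.
\begin{enumerate}
\item If $F$ is a free $kG$-module and the $kG$-module $A$ is free (or flat) over $k$, then $F\otimes A$ is free (or flat) over $kG$.
\item If $A$ is flat over $k$, then $\Tor^{kG}_j(N,A)\cong H_j(G;N\otimes A)$ for every $kG$-module $N$.
\item A map from a finitely presented module to a flat module factors through a free module. In particular, finitely presented flat modules are projective.
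\item A group of type $\FP_1$ over $k$ is finitely generated.
\end{enumerate}

From now until the end of \cref{sec:transfers}, the group $G$ is finitely generated. We fix a finite symmetric generating set $S$ and the associated left-invariant word metric $\dist$. We set $\beta:=|S|+1$. Then a ball of integral radius $\ell$ has at most $\beta^\ell$ elements.

\section{Controlled modules}\label{sec:controlled}

In this section we introduce controlled modules and their partitions of unity. We first obtain examples from characteristic modules. We then show that a partition of unity restricts the supports of a resolution.

\subsection{Partitions of unity}

\begin{ddd}
A controlled $kG$-module is a $kG$-module $M$ together with a family $(M_x)_{x\in G}$ of $k$-submodules which span $M$ and satisfy $gM_x=M_{gx}$ for all $g,x$ in $G$.
\end{ddd}

Let $M$ be a controlled $kG$-module, and let $r$ be a positive integer.

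\begin{ddd}\label{def:partition}
A partition of unity of propagation $r$ on $M$ is a family of $k$-linear maps $(e_y\colon M\to M_y)_{y\in G}$ satisfying the following conditions:
\begin{enumerate}
\item $e_y(M_x)=0$ whenever $\dist(x,y)>r$.
\item $\sum_{y\in G}e_y=\id_M$.
\end{enumerate}
\end{ddd}

The sum is finite on every element of $M$ by the first condition. We stress that no equivariance is required of the family $(e_y)_{y\in G}$.

We now assume that $G$ is of type $\FP_{d+1}$ over $k$. We choose an exact sequence $F_{d+1}\to\dots\to F_0\to k\to0$ with finitely generated free $kG$-modules $F_i$ and set
\begin{equation}\label{eq:syzygy}
M:=\coker(F_{d+1}\to F_d)\ .
\end{equation}
This module is finitely presented and fits into an exact sequence
\begin{equation}\label{eq:syzygyseq}
0\to M\to F_{d-1}\to\dots\to F_0\to k\to0\ .
\end{equation}
Since $k$ is a principal ideal domain, $M$ is free over $k$. Let $\pi\colon F_d\to M$ be the projection, and let $V$ be the $k$-span of a $kG$-basis of $F_d$. Then $F_d=\bigoplus_{x\in G}xV$, and the submodules $M_x:=\pi(xV)$ turn $M$ into a controlled module.

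\begin{prop}\label{prop:partition}
If there is a characteristic $kG$-module of flat dimension at most $d$, then the controlled module \eqref{eq:syzygy} admits a partition of unity.
\end{prop}

\begin{proof}
Let $A$, $a$ and $\lambda$ be as in \cref{def:char}. The sequence \eqref{eq:syzygyseq} stays exact after tensoring with $A$, and the modules $F_i\otimes A$ are flat. Since $A$ has flat dimension at most $d$, the module $M\otimes A$ is flat, too.

Hence the $kG$-linear map $M\to M\otimes A$, $m\mapsto m\otimes a$, factors through a free module. It therefore lifts along $\pi\otimes\id_A$ to a $kG$-linear map $\sigma\colon M\to F_d\otimes A$. As $M_1$ is finitely generated over $k$, there is a positive integer $r$ such that
\[
\sigma(M_x)\subseteq\bigoplus_{\dist(x,y)\le r}yV\otimes A
\]
holds for $x=1$. By equivariance it then holds for all $x$ in $G$. Let $\pr_y\colon F_d\to yV$ be the projection, and set
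\[
e_y:=\pi\circ\pr_y\circ(\id\otimes\lambda)\circ\sigma\ .
\]
The first condition of \cref{def:partition} holds by the choice of $r$. The second follows from $\sum_ye_y(m)=(\id\otimes\lambda)(m\otimes a)=m$.
\end{proof}

\subsection{Path complexes}

The length of a tuple $(x_0,\dots,x_j)$ of elements of $G$ is the number $\sum_{i=1}^j\dist(x_{i-1},x_i)$. Deleting an entry does not increase the length. Let $n$ and $r$ be positive integers.

\begin{ddd}
The path complex $K_{n,r}$ is the simplicial complex with vertex set $G$ whose simplices are the non-empty subsets with at most $n+1$ elements which can be listed as a tuple of length at most $rn$.
\end{ddd}

The complex $K_{n,r}$ is locally finite and has dimension at most $n$. Its simplices have diameter at most $rn$ and form finitely many $G$-orbits.

Let $M$ be a controlled $kG$-module with a partition of unity of propagation $r$, and let $P_*\to M$ be a free resolution.

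\begin{prop}\label{prop:short}
For every $n$ there are $kG$-linear maps
\[
\psi_j\colon P_j\to M\otimes C_j(K_{n,r})\ ,\qquad 0\le j\le n\ ,
\]
which commute with the differentials and with the augmentations to $M$.
\end{prop}

\begin{proof}
We consider the complex $E_*:=M\otimes C_*(G)$. For a natural number $\ell$ we let $E^\ell_j$ be the $k$-span of the elements $m\otimes(x_0,\dots,x_j)$ such that $m$ belongs to some $M_y$ and $(y,x_0,\dots,x_j)$ has length at most $\ell$. Then $E^\ell_*$ is a $G$-invariant subcomplex, and the augmentation $E^0_0\to M$ is surjective.

We define $k$-linear maps $h\colon E_j\to E_{j+1}$ by
\[
h(m\otimes(x_0,\dots,x_j)):=\sum_{w\in G}e_w(m)\otimes(w,x_0,\dots,x_j)\ .
\]
If $m$ is in $M_y$ and $e_w(m)\ne0$, then $e_w(m)$ lies in $M_w$ and $\dist(w,y)\le r$. The triangle inequality gives $h(E^\ell_j)\subseteq E^{\ell+r}_{j+1}$. Since $\sum_we_w=\id_M$, we have $\partial h+h\partial=\id$ in positive degrees. In degree zero we have $\partial h=\id$ on the kernel of the augmentation.

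We now construct an equivariant chain map $\psi'\colon P_*\to E_*$ over $\id_M$ with $\psi'(P_j)\subseteq E^{rj}_j$. In degree zero we lift $P_0\to M$ to $E^0_0$. Given $\psi'$ up to degree $j$, we set $\psi'(p):=h\psi'(\partial p)$ for the elements $p$ of a $kG$-basis of $P_{j+1}$ and extend $kG$-linearly. This has the required properties, since $\psi'(\partial p)$ is a cycle of the augmented complex and $E^{r(j+1)}_{j+1}$ is $G$-invariant.

For $j\le n$, every tuple occurring in $E^{rj}_j$ spans a simplex of $K_{n,r}$. We obtain $\psi_j$ by composing $\psi'$ with the chain map which sends a tuple with distinct entries to the corresponding oriented simplex and all other tuples to zero.
\end{proof}

\section{Separators in path complexes}\label{sec:separators}

This section contains the geometric part of the argument. In \cref{sec:mass} we show that path complexes have little mass. In \cref{sec:flags} we describe a local operation which reduces the mass of a separator. In \cref{sec:invariant} we use it to construct invariant families of separators.

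We fix $r$ and $n$ and abbreviate $K:=K_{n,r}$. We identify the points of $K$ with the probability measures on $G$ whose support is a simplex. For $y$ in $G$ we define
\[
f_y\colon K\to\R\ ,\qquad f_y(\mu):=\sum_{x\in G}\mu(x)\dist(x,y)\ .
\]
These functions are affine on simplices and satisfy $f_{gy}(g\mu)=f_y(\mu)$. We set
\[
U_y(t):=\{f_y<t\}\ ,\quad S_y(t):=\{f_y=t\}\ ,\quad b_j:=rn+1+j\ ,\quad R:=b_n\ .
\]
The following observations are immediate from the definitions and the triangle inequality.
\begin{enumerate}
\item[(U1)] Every simplex with vertex $y$ is contained in $U_y(b_0)$.
\item[(U2)] If a simplex meets $U_y(t)$, then all its vertices are within distance $t+rn$ of $y$.
\item[(U3)] If $\dist(y,y')\ge2R$, then $U_y(R)\cap U_{y'}(R)=\varnothing$.
\end{enumerate}

Let $T$ be a finite subset of $(0,R)$. We let $K(T)$ be the polyhedral complex obtained by cutting every simplex of $K$ along the sets $S_y(t)$ for all $y$ in $G$ and $t$ in $T$. By (U2), only finitely many of these sets meet a given simplex. So $K(T)$ is a locally finite $G$-invariant subdivision of $K$ into convex polytopes, with finitely many orbits of cells. Subcomplexes are always closed, and we identify them with their underlying sets.

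\subsection{Mass}\label{sec:mass}

Let $c$ be a convex polytope of dimension $j$ in a simplex of $K$.

\begin{ddd}
The mass of $c$ is
\[
\ms_j(c):=\max_{y_1,\dots,y_j\in G}\vol_j\big((f_{y_1},\dots,f_{y_j})(c)\big)\ ,
\]
where $\vol_j$ is the Lebesgue measure on $\R^j$. For $j=0$ we set $\ms_0(c):=1$.
\end{ddd}

Up to additive constants, only finitely many functions occur as restrictions of the $f_y$ to a given simplex. So the maximum exists. Whether a tuple $(y_1,\dots,y_j)$ realises it depends only on the direction of the affine span of $c$ in the simplex. Hence $\ms_j$ is a multiple of the Lebesgue measure on every $j$-dimensional polytope, and it is additive under subdivision. By summing over the $j$-dimensional cells we obtain a measure $\ms_j$ on every polyhedron of dimension at most $j$ in $K$. These measures are compatible with the action of $G$. We set
\[
\varepsilon:=\ms_n(U_1(R))\ .
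\]

\begin{lem}\label{lem:small}
For fixed $r$ and all sufficiently large $n$ we have $\varepsilon<1$.
\end{lem}

\begin{proof}
We list an $n$-simplex $\sigma$ as $(x_0,\dots,x_n)$ such that the positive integers $\ell_i:=\dist(x_{i-1},x_i)$ have sum at most $rn$. The map $(f_{y_1},\dots,f_{y_n})$ sends the vertices of $\sigma$ to points $v_0,\dots,v_n$ of $\R^n$. Each coordinate of $v_i-v_{i-1}$ has absolute value at most $\ell_i$. By Hadamard's inequality and the inequality of arithmetic and geometric means,
\[
\frac{|\det(v_1-v_0,\dots,v_n-v_{n-1})|}{n!}\le\frac{n^{n/2}\,\ell_1\cdots\ell_n}{n!}\le\frac{n^{n/2}\,r^n}{n!}\le\Big(\frac{er}{\sqrt n}\Big)^n\ .
\]
So the right-hand side bounds $\ms_n(\sigma)$.

We now count the $n$-simplices which meet $U_1(R)$. By (U2) there are at most $\beta^{R+rn}$ choices for $x_0$. There are at most $\binom{rn}{n}\le2^{rn}$ choices for $(\ell_1,\dots,\ell_n)$, and then at most $\beta^{rn}$ choices for the remaining vertices. Since $R+2rn=(3r+1)n+1$, we get
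\[
\varepsilon\le\beta\Big(\frac{2^r\beta^{3r+1}er}{\sqrt n}\Big)^n\ .
\]
This tends to zero as $n$ tends to infinity.
\end{proof}

Let $j\ge1$, and let $Z$ be a subcomplex of $K(T)$ of dimension at most $j$.

\begin{lem}\label{lem:coarea}
For every $y$ in $G$ there exists $t$ in $(b_{j-1},b_j)$ such that $Z\cap S_y(t)$ has dimension at most $j-1$ and
\[
\ms_{j-1}(Z\cap S_y(t))\le\ms_j(Z\cap U_y(b_j))\ .
\]
\end{lem}

\begin{proof}
Only finitely many cells meet $U_y(b_j)$. We discard the finitely many values which $f_y$ takes at their vertices. For the remaining $t$ in $(b_{j-1},b_j)$, the set $Z\cap S_y(t)$ has dimension at most $j-1$. Its $(j-1)$-dimensional pieces are the slices of those $j$-cells $c$ of $Z$ on which $f_y$ is not constant.

The slices of such a cell are parallel, so one tuple $(y_1,\dots,y_{j-1})$ realises the mass of all of them. Fubini's theorem for the image of $c$ under $(f_y,f_{y_1},\dots,f_{y_{j-1}})$ gives
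\[
\int_{b_{j-1}}^{b_j}\ms_{j-1}(c\cap S_y(t))\,dt\le\ms_j(c\cap U_y(b_j))\ .
\]
We sum over $c$. The assertion follows because the interval has length one.
\end{proof}

\subsection{Flags and surgery}\label{sec:flags}

For the rest of this section we assume that $n$ is so large that $\varepsilon<1$. We call a subset of $K$ small if it is contained in $U_y(R)$ for some $y$ in $G$. Let $0\le j\le n$.

\begin{ddd}
A $j$-flag over $T$ is a sequence $K=Z_n\supseteq Z_{n-1}\supseteq\dots\supseteq Z_j$ of subcomplexes of $K(T)$ with the following properties:
\begin{enumerate}
\item $\dim Z_i\le i$ for all $i$.
\item For $j<i\le n$, every connected component of $Z_i\setminus Z_{i-1}$ is small.
\end{enumerate}
A point $y$ of $G$ is heavy for the flag if $\ms_j(Z_j\cap U_y(b_j))>\varepsilon$. The flag is light if it has no heavy points.
\end{ddd}

The unique $n$-flag is light by the definition of $\varepsilon$. At the other end we have the following.

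\begin{lem}\label{lem:empty}
A light $0$-flag satisfies $Z_0=\varnothing$.
\end{lem}

\begin{proof}
The measure $\ms_0$ counts points and $\varepsilon<1$. So $Z_0$ misses all the sets $U_y(b_0)$. These cover $K$ by (U1).
\end{proof}

We encode subcomplexes by the indicator functions of their sets of cells and use the product topology.

\begin{lem}\label{lem:compact}
The $j$-flags over $T$ form a compact metrisable $G$-space, and the light ones form a closed invariant subspace.
\end{lem}

\begin{proof}
Being a nested sequence of subcomplexes of the given dimensions is a closed condition. Suppose that the component of $Z_i\setminus Z_{i-1}$ containing an open cell $c$ is not small. Only finitely many $y$ satisfy $c\subseteq U_y(R)$. For each of them, the component contains a finite connected union of open cells which contains $c$ and is not contained in $U_y(R)$. So finitely many cells witness the failure of smallness, which is therefore an open condition. Finally, whether a given point is heavy depends on only finitely many cells.
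\end{proof}

We now fix $j\ge1$ and $T$. There are only finitely many possibilities for $Z_j\cap U_1(R)$. For each one which occurs in a light $j$-flag over $T$, we choose a number $t(Z_j)$ as in \cref{lem:coarea} for $y=1$. We let $T'$ be the union of $T$ with this finite set of numbers, and we set $t_y:=t(y^{-1}Z_j)$. For every light $j$-flag over $T$ and every $y$ in $G$ we then have
\begin{equation}\label{eq:level}
b_{j-1}<t_y<b_j\ ,\qquad\dim(Z_j\cap S_y(t_y))\le j-1\ ,\qquad\ms_{j-1}(Z_j\cap S_y(t_y))\le\varepsilon\ .
\end{equation}

We let $\Omega$ be the compact $G$-space of those $(j-1)$-flags over $T'$ which extend a light $j$-flag over $T$. Every light $j$-flag over $T$ has a canonical extension in $\Omega$, given by the $(j-1)$-skeleton of $Z_j$ in $K(T')$. Indeed, the complementary components are open cells, and these are small by (U1).

Consider a flag in $\Omega$ and a subset $Y$ of $G$ whose elements have mutual distance at least $2R$.

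\begin{ddd}
The surgery along $Y$ replaces $Z_{j-1}$ by
\[
Z'_{j-1}:=\Big(Z_{j-1}\setminus\bigcup_{y\in Y}U_y(t_y)\Big)\cup\bigcup_{y\in Y}\big(Z_j\cap S_y(t_y)\big)\ .
\]
\end{ddd}

\begin{lem}\label{lem:surgery}\mbox{}
\begin{enumerate}
\item The result of the surgery belongs to $\Omega$.
\item Every cell which is added or removed has its interior in $U_y(R)$ for a unique $y$ in $Y$.
\item If $y$ in $Y$ is heavy, then the total mass of the $(j-1)$-cells added in $U_y(R)$ is strictly smaller than that of the $(j-1)$-cells removed in $U_y(R)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since the numbers $t_y$ belong to $T'$, the set $Z'_{j-1}$ is a subcomplex of $K(T')$. It is contained in $Z_j$, and it has dimension at most $j-1$ by \eqref{eq:level}. A component of $Z_j\setminus Z'_{j-1}$ misses $S_y(t_y)$ for all $y$ in $Y$. So it is either contained in one of the sets $U_y(t_y)$ or disjoint from all of them. In the first case it is small. In the second case it is a connected subset of $Z_j\setminus Z_{j-1}$ and hence also small. This proves the first assertion.

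The second assertion follows from $t_y<R$ and (U3). For the third, the added mass is at most $\varepsilon$ by \eqref{eq:level}, while the removed mass is
\[
\ms_{j-1}(Z_{j-1}\cap U_y(t_y))\ge\ms_{j-1}(Z_{j-1}\cap U_y(b_{j-1}))>\varepsilon\ .\qedhere
\]
\end{proof}

\subsection{Invariant families of flags}\label{sec:invariant}

\begin{prop}\label{prop:random}
For a suitable $T$ there exists a $G$-invariant Borel probability measure on the space of light $0$-flags over $T$.
\end{prop}

\begin{proof}
We show the analogous statement for light $j$-flags by descending induction on $j$. For $j=n$ we take $T=\varnothing$ and the Dirac measure. Suppose that the statement holds for some $j\ge1$ and $T$, and let $T'$ and $\Omega$ be as in \cref{sec:flags}. The canonical extension is continuous and equivariant. So the space of $G$-invariant probability measures on $\Omega$ is non-empty. It is compact in the weak topology.

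For a cell $c$ of $K(T')$ we let $\mu_c$ be its barycentre, which is a probability measure on $G$. We define
\[
\varphi\colon\Omega\to\R\ ,\qquad\varphi(Z):=\sum_{c\subseteq Z_{j-1},\ \dim c=j-1}\ms_{j-1}(c)\,\mu_c(1)\ .
\]
Only finitely many cells satisfy $\mu_c(1)\ne0$, so $\varphi$ is continuous. We choose an invariant probability measure on $\Omega$ which minimises the expectation of $\varphi$. We claim that a random flag $Z$ with this law is almost surely light.

Assume that this is false. Since $G$ is countable and the law is invariant, the point $1$ is then heavy with positive probability. Let $(u_x)_{x\in G}$ be independent uniform random numbers in $[0,1]$ which are independent of $Z$. We let $Y$ be the set of heavy points $y$ such that $u_y>u_x$ for all $x\ne y$ with $\dist(x,y)<2R$. The elements of $Y$ have mutual distance at least $2R$, and $1$ belongs to $Y$ with positive probability. Let $Z'$ be the result of the surgery along $Y$. The construction is equivariant, so the law of $Z'$ is an invariant measure on $\Omega$ by \cref{lem:surgery}.

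For $y$ in $G$ and a $(j-1)$-cell $c$ we define a random variable $\delta(y,c)$. It is $1$ if $y$ is in $Y$ and $c$ is added in $U_y(R)$, it is $-1$ if $y$ is in $Y$ and $c$ is removed in $U_y(R)$, and it is $0$ otherwise. By invariance we have $\EE[\delta(y,yc)]=\EE[\delta(1,c)]$. We also have $\mu_{yc}(1)=\mu_c(y^{-1})$. Consequently,
\begin{align*}
\EE[\varphi(Z')-\varphi(Z)]&=\sum_y\sum_c\EE[\delta(y,c)]\,\ms_{j-1}(c)\,\mu_c(1)\\
&=\sum_c\EE[\delta(1,c)]\,\ms_{j-1}(c)\sum_y\mu_c(y^{-1})\\
&=\EE\Big[\sum_c\delta(1,c)\,\ms_{j-1}(c)\Big]\ ,
\end{align*}
where all sums have only finitely many non-zero terms. The last sum vanishes if $1$ is not in $Y$, and by \cref{lem:surgery} it is negative if $1$ is in $Y$. So the expectation of $\varphi$ has strictly decreased. This contradiction proves the claim and completes the induction.
\end{proof}

For residually finite groups the measure can be replaced by a single periodic flag.

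\begin{prop}\label{prop:periodic}
Assume that $G$ is residually finite. Then there is a subgroup $H$ of finite index with the following properties:
\begin{enumerate}
\item No non-trivial element of $H$ preserves a non-empty small subset of $K$.
\item For a suitable $T$ there exists an $H$-invariant light $0$-flag over $T$.
\end{enumerate}
\end{prop}

\begin{proof}
We choose a normal subgroup $H$ of finite index which contains no non-trivial element of word length less than $2R$. Since $\dist(y,hy)=\dist(1,y^{-1}hy)$, the elements of every orbit $Hy$ have mutual distance at least $2R$. So the first assertion follows from (U3). In particular, $H$ acts freely on the cells of every $K(T)$.

For the second assertion we again use descending induction. An $H$-invariant light $j$-flag over $T$ has only finitely many $H$-invariant extensions in $\Omega$, and the canonical extension is one of them. We choose one which minimises the sum of $\ms_{j-1}(c)$ over representatives $c$ of the $H$-orbits of $(j-1)$-cells of $Z_{j-1}$. If some $y$ were heavy, then by \cref{lem:surgery} the surgery along $Hy$ would give an $H$-invariant extension with a smaller sum. So the chosen extension is light.
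\end{proof}

\section{Transfers}\label{sec:transfers}

In this section we turn flags into chain maps and average them. We then deduce the descent theorem and \cref{thm:main}.

\subsection{Averaging over flags}

\begin{theorem}\label{thm:transfer}
Let $r$ be a positive integer. For all sufficiently large $n$ the following assertions hold:
\begin{enumerate}
\item There are a positive integer $\Delta$ and a $G$-equivariant, augmentation-preserving chain map
\[
\Theta\colon C_*(K_{n,r};\Z[1/\Delta])\to\bar C_*(G;\Z[1/\Delta])
\]
which vanishes in degree $n$.
\item If $G$ is residually finite, then there is such a chain map with coefficients in $\Z$ which is equivariant for a subgroup of finite index.
\end{enumerate}
\end{theorem}

\begin{proof}
We take $n$ as in \cref{lem:small} and consider a light $0$-flag $Z$ over some $T$. By \cref{lem:empty}, the components of the sets $Z_i\setminus Z_{i-1}$ for $1\le i\le n$ form a partition of $K$. We call them the pieces of $Z$. The interior of every cell $c$ of $K(T)$ lies in a unique piece $P(c)$, and we call the corresponding index $i$ the level of $c$.

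Let $c$ be a face of $c'$. Then the level of $c$ is at most that of $c'$. If the levels agree, then $P(c)=P(c')$, since the union of the two interiors is connected.

Let $L$ be the barycentric subdivision of $K(T)$. Its $j$-simplices are the chains of cells $c_0<\dots<c_j$. Every function $v$ from the set of pieces to $G$ induces an augmentation-preserving chain map
\[
\theta_{Z,v}\colon C_*(L;\Z)\to\bar C_*(G;\Z)\ ,\qquad(c_0<\dots<c_j)\mapsto\big(v(P(c_0)),\dots,v(P(c_j))\big)\ .
\]
Along a chain of $n+1$ cells the levels form a non-decreasing sequence in $\{1,\dots,n\}$. So two consecutive cells have the same level and hence the same piece. It follows that $\theta_{Z,v}$ vanishes in degree $n$. We let $\Theta_{Z,v}$ be its composition with the $G$-equivariant subdivision map $C_*(K;\Z)\to C_*(L;\Z)$.

For the second assertion we take $H$ and $Z$ from \cref{prop:periodic}. The group $H$ acts freely on the set of pieces, so we can choose an $H$-equivariant function $v$. Then $\Theta_{Z,v}$ is the desired map.

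For the first assertion we let $Z$ be a random flag with the law from \cref{prop:random}. Let $(u_x)_{x\in G}$ be independent uniform random numbers in $[0,1]$ which are independent of $Z$. For a piece $P$, the union of the supports of its points is a finite subset of $G$ of diameter at most $2(R+rn)$ by (U2). We let $v(P)$ be the element $x$ of this set for which $u_x$ is largest. It is almost surely unique.

For each simplex $\sigma$ of $K$, the random chain $\Theta_{Z,v}(\sigma)$ takes only finitely many values. So
\[
\Theta_\R(\sigma):=\EE[\Theta_{Z,v}(\sigma)]
\]
is a well-defined element of $\bar C_*(G;\R)$. This gives an augmentation-preserving chain map with real coefficients which vanishes in degree $n$. It is $G$-equivariant because the joint law of $Z$ and $u$ is invariant and the construction is natural.

We finally apply a $\Q$-linear map $\R\to\Q$ fixing $1$ to all coefficients. This preserves all the listed properties. Since $K$ has finitely many orbits of simplices, the resulting coefficients have a common denominator $\Delta$.
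\end{proof}

\subsection{The descent theorem}

Let $M$ be a controlled $kG$-module.

\begin{theorem}\label{thm:descent}
Assume:
\begin{enumerate}
\item $M$ is free over $k$.
\item $M$ admits a partition of unity.
\end{enumerate}
Then $M[1/\Delta]$ has finite projective dimension over $k[1/\Delta]G$ for some positive integer $\Delta$. If $G$ is residually finite, then $M$ has finite projective dimension over $kH$ for some subgroup $H$ of finite index.
\end{theorem}

\begin{proof}
Let $r$ be the propagation of the partition of unity, and choose $n$ and $\Theta$ as in \cref{thm:transfer}. In the first case we set $(k',G'):=(k[1/\Delta],G)$. In the second case we set $(k',G'):=(k,H)$, where $H$ is the subgroup for which $\Theta$ is equivariant. We write $M':=k'\otimes M$.

Let $P_*\to M$ be a free resolution, and let $\psi_j$ be as in \cref{prop:short}. After extending scalars to $k'$, the maps $(\id\otimes\Theta)\circ\psi_j$ for $j\le n$ commute with differentials and augmentations. The one for $j=n$ is zero. We can therefore extend them by zero to a $k'G'$-linear chain map
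\[
k'\otimes P_*\to M'\otimes_{k'}\bar C_*(G;k')
\]
over $\id_{M'}$. Its source and target are free resolutions of $M'$ over $k'G'$, so it is a chain homotopy equivalence. As it vanishes in degree $n$, we conclude that $\Ext^n_{k'G'}(M',N)=0$ for every $k'G'$-module $N$.
\end{proof}

\begin{rem}
The integer $\Delta$ cannot be omitted. If $G$ is finite, then the trivial module $\Z$ with $M_x=\Z$ for all $x$ admits a partition of unity. It has infinite projective dimension unless $G$ is trivial.
\end{rem}

\begin{proof}[Proof of \cref{thm:main}]
Let $A$ be a characteristic module of flat dimension at most $d$, and let $M$ be as in \eqref{eq:syzygy}. By \cref{prop:partition} and \cref{thm:descent}, the module $M':=k'\otimes M$ has finite projective dimension over $k'G'$. Here $(k',G')=(k[1/\Delta],G)$ in case (a), and $(k',G')=(k,H)$ in case (b). In view of \eqref{eq:syzygyseq}, the dimension $\cd_{k'}G'$ is finite. It remains to bound it by $d$.

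Let $m$ be the largest integer such that $H_m(G';N)\ne0$ for some $k'G'$-module $N$. The module $A':=k'\otimes A$ has flat dimension at most $d$ over $k'G'$. The inclusion $k'\to A'$ given by the fixed element splits over $k'$. We therefore have an exact sequence
\[
H_{m+1}(G';N\otimes_{k'}(A'/k'))\to H_m(G';N)\to H_m(G';N\otimes_{k'}A')\ .
\]
The left term vanishes by the choice of $m$, and the right term vanishes if $m>d$. Hence $m\le d$. By \eqref{eq:syzygyseq}, this implies that $M'$ is flat over $k'G'$. Since it is also finitely presented, it is projective. So $\cd_{k'}G'\le d$.
\end{proof}

\section{Applications}\label{sec:applications}

We now construct characteristic modules in four situations and prove the remaining statements from the introduction. These constructions are standard, and we include them for completeness.

For a group $G$ we let $B$ denote the module of functions $G\to k$ with finite image, on which $G$ acts by left or right translations. It is torsion-free and hence flat over $k$. The constant function $1$ and the evaluation at a point show that $B$ is characteristic as soon as it has finite flat dimension.

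\subsection{Coarse embeddings}

A map $f\colon G\to H$ between groups is a coarse embedding if the following holds for every subset $E$ of $G\times G$: the set $\{x^{-1}x'\mid(x,x')\in E\}$ is finite if and only if $\{f(x)^{-1}f(x')\mid(x,x')\in E\}$ is finite. Quasi-isometries between finitely generated groups are examples. The proof of the next lemma is an algebraic version of the couplings used in \cite{Sha,Sau}.

\begin{lem}\label{lem:embedding}
If $G$ is finitely generated and embeds coarsely into $H$, then $B$ has flat dimension at most $\cd_kH$ over $kG$.
\end{lem}

\begin{proof}
We may assume that $f(1)=1$. Then $f(G)$ lies in a finitely generated subgroup, so we may assume that $H$ is finitely generated. We let $\cB$ be the module of functions $\phi\colon G\times H\to k$ with finite image such that $\dist(f(x),y)$ is bounded on the support of $\phi$. Right translations give commuting actions of $G$ and $H$ on $\cB$.

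Let $\cB_0$ consist of the elements of $\cB$ supported on the graph of $f$. Then $\cB$ is the direct sum of the $H$-translates of $\cB_0$. So $\cB$ is flat over $kH$, and summation over $y$ identifies its $H$-coinvariants with $B$. This identification is $G$-equivariant.

For $y$ in $H$ we choose $q(y)$ in $G$ such that $\dist(f(q(y)),y)$ is minimal. On the support of an element of $\cB$ the distance $\dist(f(q(y)),f(x))$ is bounded. Hence $q(y)^{-1}x$ takes only finitely many values there. It follows that $\cB$ is the direct sum of the $G$-translates of the $k$-submodule of elements supported on $\{(q(y),y)\mid y\in H\}$. So $\cB$ is also flat over $kG$.

If $P_*$ is a projective resolution of $k$ over $kH$ of length $\cd_kH$, then $P_*\otimes_{kH}\cB$ is a flat resolution of $B$ over $kG$ of the same length.
\end{proof}

\begin{proof}[Proof of \cref{thm:coarse}\,\eqref{it:emb}]
We may assume that $\cd_\Q H$ is finite. Then the assertion follows from \cref{lem:embedding} and \cref{thm:main} for $k=\Q$.
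\end{proof}

\begin{proof}[Proof of \cref{kor:qi}]
Being of type $\FP_\infty$ over a given commutative ring is a quasi-isometry invariant of finitely generated groups, see \cite{Alo} for $\Z$ and \cite{Li} in general. The first assertion now follows by applying \cref{thm:coarse}\,\eqref{it:emb} in both directions. For the second we apply \cref{lem:embedding} and \cref{thm:main}\,(b) with $k=\Z$, and use that type $\FP_\infty$ passes to subgroups of finite index.
\end{proof}

\subsection{Asymptotic dimension}

Let $G$ be finitely generated. Recall that $\asdim G\le d$ if and only if for every $\rho>0$ there is a partition of $G$ into uniformly bounded sets such that every set of diameter at most $\rho$ meets at most $d+1$ of them.

\begin{proof}[Proof of \cref{thm:coarse}\,\eqref{it:asdim}]
Let $k=\Q$ and $\asdim G\le d$. By \cref{thm:main} it suffices to show that $B$ has flat dimension at most $d$.

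Let $\Lambda_*$ be the oriented chain complex of the full simplex on $G$. Its simplices have finite stabilisers, so $B\otimes\Lambda_*$ is a projective resolution of $B$. We identify $B\otimes\Lambda_j$ with the functions $\phi\colon G\to\Lambda_j$ with finite image, with the action $(g\phi)(w)=g\phi(g^{-1}w)$.

Let $p\colon G\to G$ be a map at bounded distance from the identity. For $w$ in $G$ we set $p_w(x):=wp(w^{-1}x)$, and we define $(p_\#\phi)(w):=(p_w)_*\phi(w)$. The function $p_\#\phi$ has finite image since $\dist(p_w(x),x)$ is bounded uniformly in $w$ and $x$. The relation $p_{gw}(gx)=gp_w(x)$ shows that $p_\#$ is an equivariant chain map over $\id_B$. So it induces the identity on $\Tor^{\Q G}_*(N,B)$ for every module $N$.

A cycle in $N\otimes_{\Q G}(B\otimes\Lambda_{d+1})$ involves only simplices of diameter at most some $\rho$. We choose a partition as above for this $\rho$ and let $p$ collapse each member to one of its points. Then every $p_w$ identifies two vertices of each of these simplices, so $p_\#$ annihilates the cycle. Hence $\Tor^{\Q G}_{d+1}(N,B)=0$.
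\end{proof}

\subsection{Gorenstein dimension}

By \cite[Lem.~2.17]{CFH}, a module of finite Gorenstein projective dimension $d$ embeds into a module of projective dimension $d$ with Gorenstein projective cokernel. Assume that $\Gcd_kG=d$ is finite, and let $k\to A$ be such an embedding. Its cokernel is a submodule of a projective module and hence free over $k$. So $A$ is a characteristic module of flat dimension at most $d$.

\begin{proof}[Proof of \cref{thm:coarse}\,\eqref{it:gcd}]
The inequality $\Gcd_\Q G\le\cd_\Q G$ holds for all groups. The reverse inequality follows from the preceding discussion and \cref{thm:main}.
\end{proof}

\begin{kor}\label{kor:talelli}
Assume:
\begin{enumerate}
\item $G$ is of type $\FP_\infty$ over $\Z$.
\item $\Gcd_\Z G=d$ is finite.
\end{enumerate}
Then $\cd_{\Z[1/\Delta]}G\le d$ for some positive integer $\Delta$, and the orders of the finite subgroups of $G$ are bounded. If $G$ is residually finite, then it has virtual cohomological dimension at most $d$.
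\end{kor}

\begin{proof}
The two bounds on the dimension are \cref{thm:main} for $k=\Z$. By a theorem of Kropholler \cite{Kro}, a group of type $\FP_\infty$ over $\Z$ with finite rational cohomological dimension has a bound on the orders of its finite subgroups.
\end{proof}

\subsection{Complexes with finite-dimensional homology}

Let $k=\Q$. We consider a complex $C_*$ of finitely generated projective $\Q G$-modules concentrated in degrees $0,\dots,\ell$.

\begin{prop}\label{prop:perfect}
Assume that $H_*(C)$ is non-zero and finite-dimensional over $\Q$, and let $m$ be the largest integer with $H_m(C)\ne0$. Then $G$ is of type $\FP$ over $\Q$, and $\cd_\Q G\le\ell-m$.
\end{prop}

\begin{proof}
We first show by induction on $j$ that all finite-dimensional $\Q G$-modules are of type $\FP_j$. This is clear for $j=0$. Suppose that it holds for $j$. Let $s$ be the lowest degree in which $C$ has homology, and set $V:=H_s(C)$.

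In the derived category, the truncation $\tau_{>s}C$ is a finite iterated extension of the modules $H_i(C)$ with $i>s$, placed in degree $i$. So it is represented by a bounded below complex of projectives which is finitely generated in degrees at most $s+j+1$. The cone of $\tau_{>s}C\to C$ is then represented by such a complex which is finitely generated in degrees at most $s+j+2$. Its only homology is $V$ in degree $s$. Splitting off its contractible bottom part shows that $V$ is of type $\FP_{j+2}$.

Tensoring with a finite-dimensional module preserves this property. Every finite-dimensional module $W$ is a direct summand of $V\otimes V^*\otimes W$, since $\dim V$ is invertible in $\Q$. This completes the induction and shows that $G$ is of type $\FP_\infty$ over $\Q$.

Let $U:=H_m(C)$. The module $\coker(C_{m+1}\to C_m)$ contains $U$ and has the projective resolution $C_\ell\to\dots\to C_m$. Hence
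\[
A:=\coker(C_{m+1}\to C_m)\otimes U^*
\]
has projective dimension at most $\ell-m$. It contains the non-zero fixed vector of $U\otimes U^*$ corresponding to $\id_U$. We conclude by \cref{thm:main}.
\end{proof}

\begin{proof}[Proof of \cref{thm:covers}]
For \eqref{it:cover} we apply \cref{prop:perfect} to the rational cellular chain complex of the universal cover.

For \eqref{it:quot} we choose a resolution $P_*$ of $\Q$ by finitely generated projective $\Q\Gamma$-modules of length $\cd_\Q\Gamma$. We apply \cref{prop:perfect} to the complex $\Q\otimes_{\Q N}P_*$ of $\Q[\Gamma/N]$-modules, whose homology is $H_*(N;\Q)$.

Assertion \eqref{it:burg} is the case $\Gamma=Z_g$ and $N=\langle g\rangle$, in which $m=1$.
\end{proof}

\begin{thebibliography}{BEKW20}

\bibitem[Alo94]{Alo}
J.~M. Alonso.
\newblock Finiteness conditions on groups and quasi-isometries.
\newblock {\em J. Pure Appl. Algebra}, 95:121--129, 1994.

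\bibitem[Alp]{Alp}
H.~Alpert.
\newblock Growth in the universal cover under large simplicial volume.
\newblock Preprint, 2024.

\bibitem[BCKW]{BCKW}
U.~Bunke, D.-C. Cisinski, D.~Kasprowski, and C.~Winges.
\newblock Controlled objects in left-exact $\infty$-categories and the Novikov conjecture.
\newblock arXiv:1911.02338.

\bibitem[BDT09]{BDT}
A.~Bahlekeh, F.~Dembegioti, and O.~Talelli.
\newblock Gorenstein dimension and proper actions.
\newblock {\em Bull. Lond. Math. Soc.}, 41:859--871, 2009.

\bibitem[BEKW20]{BEKW}
U.~Bunke, A.~Engel, D.~Kasprowski, and C.~Winges.
\newblock Injectivity results for coarse homology theories.
\newblock {\em Proc. Lond. Math. Soc. (3)}, 121:1619--1684, 2020.

\bibitem[Bro82]{Bro}
K.~S. Brown.
\newblock {\em Cohomology of groups}, volume~87 of {\em Graduate Texts in Mathematics}.
\newblock Springer, 1982.

\bibitem[BS21]{BS}
S.~Braun and R.~Sauer.
\newblock Volume and macroscopic scalar curvature.
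\newblock {\em Geom. Funct. Anal.}, 31:1321--1376, 2021.

\bibitem[Bur85]{Bur}
D.~Burghelea.
\newblock The cyclic homology of the group rings.
\newblock {\em Comment. Math. Helv.}, 60:354--365, 1985.

\bibitem[CFH06]{CFH}
L.~W. Christensen, A.~Frankild, and H.~Holm.
\newblock On Gorenstein projective, injective and flat dimensions---a functorial description with applications.
\newblock {\em J. Algebra}, 302:231--279, 2006.

\bibitem[CK98]{CK}
J.~Cornick and P.~H. Kropholler.
\newblock Homological finiteness conditions for modules over group algebras.
\newblock {\em J. London Math. Soc. (2)}, 58:49--62, 1998.

\bibitem[EM20]{EM}
A.~Engel and M.~Marcinkowski.
\newblock Burghelea conjecture and asymptotic dimension of groups.
\newblock {\em J. Topol. Anal.}, 12:321--356, 2020.

\bibitem[Ger93]{Ger}
S.~M. Gersten.
\newblock Quasi-isometry invariance of cohomological dimension.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 316:411--416, 1993.

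\bibitem[Gro83]{Gro}
M.~Gromov.
\newblock Filling Riemannian manifolds.
\newblock {\em J. Differential Geom.}, 18:1--147, 1983.

\bibitem[HLLR21]{HLLR}
F.~Hebestreit, M.~Land, W.~L\"uck, and O.~Randal-Williams.
\newblock A vanishing theorem for tautological classes of aspherical manifolds.
\newblock {\em Geom. Topol.}, 25:47--110, 2021.

\bibitem[KM98]{KM}
P.~H. Kropholler and G.~Mislin.
\newblock Groups acting on finite dimensional spaces with finite stabilizers.
\newblock {\em Comment. Math. Helv.}, 73:122--136, 1998.

\bibitem[Kro93]{Kro}
P.~H. Kropholler.
\newblock On groups of type $(\FP)_\infty$.
\newblock {\em J. Pure Appl. Algebra}, 90:55--67, 1993.

\bibitem[Li18]{Li}
X.~Li.
\newblock Dynamic characterizations of quasi-isometry and applications to cohomology.
\newblock {\em Algebr. Geom. Topol.}, 18:3477--3535, 2018.

\bibitem[Mar]{Mar}
A.~Margolis.
\newblock Coarse homological invariants of metric spaces.
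\newblock Preprint, 2024.

\bibitem[MT00]{MT}
G.~Mislin and O.~Talelli.
\newblock On groups which act freely and properly on finite dimensional homotopy spheres.
\newblock In {\em Computational and geometric aspects of modern algebra}, volume 275 of {\em London Math. Soc. Lecture Note Ser.}, pages 208--228. Cambridge University Press, 2000.

\bibitem[Nab22]{Nab}
A.~Nabutovsky.
\newblock Linear bounds for constants in Gromov's systolic inequality and related results.
\newblock {\em Geom. Topol.}, 26:3123--3142, 2022.

\bibitem[Ope]{OAI}
OpenAI.
\newblock Preprint on the Bass trace conjecture for complex group rings, 2026.
\newblock Cited from memory.

\bibitem[Pap20]{Pap}
P.~Papasoglu.
\newblock Uryson width and volume.
\newblock {\em Geom. Funct. Anal.}, 30:574--587, 2020.

\bibitem[Sau06]{Sau}
R.~Sauer.
\newblock Homological invariants and quasi-isometry.
\newblock {\em Geom. Funct. Anal.}, 16:476--515, 2006.

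\bibitem[Sha04]{Sha}
Y.~Shalom.
\newblock Harmonic analysis, cohomology, and the large-scale geometry of amenable groups.
\newblock {\em Acta Math.}, 192:119--185, 2004.

\bibitem[Tal07]{Tal}
O.~Talelli.
\newblock On groups of type $\Phi$.
\newblock {\em Arch. Math.}, 89:24--32, 2007.

\end{thebibliography}

\end{document}
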